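\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\Sg}{\mathbf{\Sigma}^0}
\newcommand{\Pg}{\mathbf{\Pi}^0}
\newcommand{\Dg}{\mathbf{\Delta}^0}
\newcommand{\CC}{\mathcal{C}}

\title{Borel coloring of function graphs with unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the finite Borel chromatic numbers of graphs generated by $n$ Borel functions have no upper bound linear in $n$. In particular, the $2n+1$ conjecture is false for all large $n$. We also extend Chen's $(2n+1)$-coloring theorem from bounded degrees to in-degrees of slow doubly exponential growth along forward orbits.
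\end{abstract}

\maketitle

\section{Introduction}

Borel self-maps $f_1,\dots,f_n$ of a standard Borel space generate a \textit{function graph} $G$, in which two distinct points are adjacent when some $f_i$ sends one to the other. We write $\chi_B(G)$ for its Borel chromatic number. Kechris, Solecki and Todor\v{c}evi\'c~\cite{KST99} asked whether $2n+1$ colors suffice when the fibers of the $f_i$ have bounded size. Chen recently showed that they do.

\begin{theorem}[{\cite[Theorem~1.3]{Che26}}]\label{thm:chen}
A graph generated by $n$ bounded-to-one Borel functions satisfies $\chi_B(G)\le 2n+1$.
\end{theorem}

Following~\cite{Wan26}, let $u(n)$ be the supremum of the finite values of $\chi_B(G)$ over all graphs generated by $n$ Borel functions. The $2n+1$ conjecture asserts that the next question has a positive answer.

\begin{question}[{\cite[Problem~5.8]{KM20}; \cite[Question~1.2]{Wan26}; cf.\ \cite[Problem~4.9]{KST99}}]\label{q}
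Is $u(n)=2n+1$ for every $n$?
\end{question}

Palamourdas~\cite{Pal12} proved that $u(2)=5$, $u(3)\le8$ and $u(n)\le\binom{n+2}2$, and the last bound was lowered by two in~\cite{MP21}. The best upper bound for large $n$ is Wang's $u(n)=O(n^{3/2})$~\cite{Wan26}. For measurable colorings $2n+1$ colors always suffice~\cite{PG26,BHSW26}. The lower bound has remained $2n+1$. It is attained by a complete graph and, by the determinacy method of Marks~\cite{Mar16}, by acyclic graphs.

We answer Question~\ref{q} negatively, and rule out every linear bound.

\begin{theorem}\label{thm:main}
We have $u(n)/n\to\infty$. That is, for every $C$ and all sufficiently large $n$, some graph generated by $n$ Borel functions satisfies $Cn<\chi_B(G)<\aleph_0$.
\end{theorem}

So the degree hypothesis in Theorem~\ref{thm:chen} cannot be replaced by $\chi_B(G)<\aleph_0$ alone. It can, however, be weakened considerably. Let $d_j(x)$ be the largest number of in-neighbors of a vertex reached from $x$ by at most $j$ applications of the functions.

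\begin{theorem}\label{thm:growth}
Let $G$ be generated by $n$ finite-to-one Borel functions, with $\chi_B(G)<\aleph_0$. Suppose there is $\theta>n/(n+1)$ such that $\sum_j\theta^j\log(2+d_j(x))<\infty$ for every $x$. Then $\chi_B(G)\le2n+1$.
\end{theorem}

Bounded degree graphs have finite Borel chromatic number~\cite[Proposition~4.6]{KST99}, so this contains Theorem~\ref{thm:chen}. The proof uses the recoloring scheme of~\cite{BHSW26,Che26} with multiplicative weights~\cite{LW94}.

Like Marks's theorem, Theorem~\ref{thm:main} rests on Borel determinacy. Its proof also uses the analysis of Wadge classes by separated unions, due to Wadge and Louveau~\cite{Lou83}, online matching~\cite{FFP88}, stable lotteries~\cite{CJMW20} and multiplicative weights. Pointers moving along words, which we use for a lower bound, are used for upper bounds in~\cite{ABFGLS14,Wan26}.

\section{Proof of Theorem~\ref{thm:main}}

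\noindent In this section $X=2^{\mathbb N}$ and $[m]=\{1,\dots,m\}$. Subsets of $X$ and maps on $X$ are Borel.

\noindent We write $S<S'$ when every element of $S$ precedes every element of $S'$. Subwords need not be consecutive.

\noindent Sets of colors are taken large and of suitably divisible size, so that expressions which count objects are integers.

\subsection{A covering statement}

Let $\mathcal B$ be a finite indexed family of surjections $X\to[k]$. Cut $X$ into clopen copies of itself, one for each member of $\mathcal B$, and let $A:X\to[k]$ act on each copy as that member. A \textit{follower} is a map $B\circ g$ with $B\in\mathcal B$ and $g:X\to X$ continuous. A list of followers \textit{covers} $U\subseteq[k]$ if, whenever $A(x)\in U$, one of them takes the value $A(x)$ at $x$.

\begin{proposition}\label{prop}
For every $\eps>0$ there is $k_0$ such that, for all $k$ and $\mathcal B$, every set of $k_0$ colors has a nonempty subset $U$ covered by at most $4\eps|U|$ followers.
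\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prop}]
Constant maps are followers. So repeated use of the proposition covers $[k]$ by at most $4\eps k+k_0$ followers. It suffices to show that $u(n)>k$ whenever $n\ge4\eps k+k_0$.

Put $m=2^k(n+1)$. Fix a Borel surjection $x\mapsto(b_i^x,g_i^x)_{i\le n}$ from $X$ onto the Polish space $([m]\times C(X,X))^n$. On $[m]\times X$ define
\[
f_i(a,x)=\begin{cases}(b_i^x,\,g_i^x(x))&\text{if }b_i^x\ne a,\\(a,x)&\text{otherwise.}\end{cases}
\]
The first coordinate is a proper $m$-coloring. Suppose that $(a,x)\mapsto B_a(x)$ is a Borel proper $k$-coloring. Some $n+1$ of the maps $B_a$ have the same range; let them form $\mathcal B$. Cover that range by $n$ followers, and pick a member $B_a$ whose index is used by none of them. We get indices $b_i\ne a$ and continuous maps $g_i$ with $B_a(x)\in\{B_{b_i}(g_i(x)):i\le n\}$ for all $x$. If $x$ codes $(b_i,g_i)_{i\le n}$, then $(a,x)$ has the color of a neighbor, a contradiction.
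\end{proof}

The rest of the section proves Proposition~\ref{prop}. For a set $S$ of colors, we ask how complicated a map into $S$ must be in order to differ from $A$ everywhere. Below that complexity, determinacy produces followers. At that complexity, we can confine $A(x)$ to a short list of colors. The work lies in closing the gap between the two.

\subsection{Ranks and clocks}

Write $P\preceq P'$ if $P$ is Wadge reducible to the disjoint sum of $P'$ and its complement. By Wadge's lemma and the Wadge--Martin theorem~\cite[21.14, 21.15]{Kec95}, this is a prewellordering of the Borel sets. It defines their \textit{ranks}, and rank $0$ means clopen. An \textit{algebra} is a nonempty proper initial segment of $\preceq$ closed under finite unions.

Fix an algebra $\Gamma$. For $O\in\Sg_\zeta$, let $\Gamma^\zeta(O)$ consist of the sets $\bigcup_i(P_i\cap D_i)$, where $P_i\in\Gamma$ and $(D_i)$ is a countable partition of $O$ into $\Dg_\zeta$ sets. Note that $O\in\Gamma^\zeta(O)$. The \textit{level} of $\Gamma$ is the least $\xi\ge1$ such that $\Gamma^\xi(O)\not\subseteq\Gamma$ for some $O$. We write $\Gamma(O)=\Gamma^\xi(O)$.

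\begin{lemma}\label{lem:level}
We have $\Gamma(X)=\Gamma$. If $P\notin\Gamma$, then $R\preceq P$ for all $O\in\Sg_\xi$ and $R\in\Gamma(O)$.
\end{lemma}

\begin{proof}
For $\xi=1$ the first assertion follows from compactness. Let $\xi>1$ and $P\in\Gamma(X)$. Then $\Sg_\zeta\subseteq\Gamma$ for $\zeta<\xi$, and $X$ is covered by sets $D_i\in\bigcup_{\zeta<\xi}\Pg_\zeta$ with $P\cap D_i\in\Gamma$. We use Kuratowski's change of topology~\cite[22.18]{Kec95}.

If $\xi=\zeta+1$, take a finer Polish topology contained in $\Sg_\zeta$ in which all $D_i$ are closed. Let $O$ be the union of its open sets $V$ with $P\cap V\in\Gamma$. Then $P\cap O\in\Gamma^\zeta(O)\subseteq\Gamma$. If $O\ne X$, the Baire category theorem gives an open $V$ and an $i$ with $\emptyset\ne V\setminus O\subseteq D_i$. Then $P\cap V\in\Gamma$, a contradiction.

If $\xi$ is a limit, take increasing finer Polish topologies $\mathcal T_i\subseteq\Sg_{\zeta_i}$, with $\zeta_i<\xi$ and $D_i$ clopen in $\mathcal T_i$. Fix complete metrics for them. If $P\notin\Gamma$, we can choose decreasing sets $V_i\in\mathcal T_i$ such that $P\cap V_i\notin\Gamma$, $V_i\cap D_i=\emptyset$, and $V_i$ has diameter at most $2^{-i}$ in the first $i$ metrics. They converge in every $\mathcal T_i$ to the same point. That point lies in no $D_i$, a contradiction.

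Finally, if $R\not\preceq P$, then $P$ and its complement reduce to $R$. So $P\in\Gamma(O_1)$ and $X\setminus P\in\Gamma(O_2)$, where $O_1\cup O_2=X$. Hence $P\in\Gamma(X)=\Gamma$.
\end{proof}

By Wadge's lemma, for each $\zeta$ either $\Sg_\zeta\subseteq\Gamma$ or $\Gamma\subseteq\Dg_\zeta$. So either $\Sg_\xi\subseteq\Gamma$, and we call $\Gamma$ \textit{thick}, or $\Gamma=\Dg_\xi$, and we call it \textit{thin}.

A \textit{process} is a sequence of $\Dg_\xi$-measurable maps on $X$ with finite ranges, viewed as the stages of a computation on input $x$. The set of inputs for which something happens at some stage is in $\Sg_\xi$; we call it an \textit{event}. A \textit{clock} is a bounded map $N:X\to\mathbb N$ with every $\{N\ge i\}$ in $\Sg_\xi$. Equivalently, it is the limit of a bounded nondecreasing process starting at $0$.

A set $P$ \textit{has clock $N$} if, for each $i$, it agrees on $\{N=i\}$ with some $P_i\in\Gamma(\{N\ge i\})$. The sets with a given clock form a Boolean algebra containing $\Gamma$. Let $\CC_\ell$ be the class of sets having a clock bounded by $\ell$. It is an initial segment of $\preceq$, it is closed under patching along finite $\Dg_\xi$ partitions, and $\CC_0=\Gamma$. We record four facts.
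\begin{enumerate}
\item[(C1)] Let $P$ have clock $N$ and let $O$ be an event. Then some set in $\Gamma(O)$ agrees with $P$ at each $x\in O$ for which $N$ does not increase after $O$ occurs. (Partition $O$ by the stage at which it occurs and the value $i$ of the clock at that stage, and use $P_i$.) In particular, $P$ has clock $N+N'$ for any clock $N'$.
\item[(C2)] If $P$ has clock $N$, then $P\cap\{i\le N<i+\ell\}\in\CC_{\ell+1}$.
\item[(C3)] If $P\notin\Gamma$, each member of $\CC_\ell$ is a Boolean combination of $2\ell+1$ sets $\preceq P$. This follows from Lemma~\ref{lem:level}.
\item[(C4)] If $\Gamma$ is thin, $\CC_\ell$ consists of the limits of two-valued processes with at most $\ell$ changes.
\end{enumerate}
Thus $\bigcup_\ell\CC_\ell$ is the least algebra properly containing $\Gamma$.

To a rank $\alpha>0$ we attach the largest algebra $\Gamma$ whose sets have rank less than $\alpha$, its level $\xi$, and the least $L\ge1$ such that $\CC_L$ contains the sets of rank $\alpha$. Then every set in $\CC_{L-1}$ has rank less than $\alpha$.

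\subsection{Patterns, hulls and words}

A \textit{class of patterns} is a class of partial maps from $X$ to $[k]$, closed under continuous precomposition and finite clopen patching. An \textit{avoider} is a total map that differs from $A$ everywhere. A class is \textit{held} if it contains no avoider.

\begin{lemma}\label{lem:follow}
Every pattern in a held class extends to a follower.
\end{lemma}

\begin{proof}
Suppose $P$ extends to no follower. For $B\in\mathcal B$, let players I and II alternately choose the bits of $x$ and $y$, where II wins if $P(x)$ is undefined or equals $B(y)$. Player II has no winning strategy. By Borel determinacy there is a continuous $\sigma_B$ such that $P\circ\sigma_B$ is total and differs from $B$ everywhere. Patching these maps gives an avoider.
\end{proof}

A set $S$ of colors is \textit{held for} classes $(\Lambda_c)_{c\in S}$ if the partial maps $P$ into $S$ with $P^{-1}(c)\in\Lambda_c$ form a held class. It is \textit{held at} ranks $(\beta_c)$ if this is true for the classes of sets of rank at most $\beta_c$. Being held passes to subsets and to smaller classes.

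The \textit{multiplicity} of sets $(H_c)_{c\in U}$ is $\max_x|\{c:x\in H_c\}|$. Their \textit{density} is the multiplicity divided by $|U|$. They form a \textit{hull} if $A^{-1}(c)\subseteq H_c$ for all $c$. If every $r$-set $S\subseteq U$ has an avoider $P_S:X\to S$, then
\begin{equation}\label{eq:hull}
H_c=X\setminus\bigcup_S P_S^{-1}(c)
\end{equation}
is a hull of multiplicity less than $r$. Applying this separately to groups of $r/\gamma$ colors gives a \textit{grouped hull} of density at most $\gamma$. The number of fibers used for each of its sets does not depend on $|U|$.

Now let $(\Gamma_c)_{c\in U}$ be algebras of one level $\xi$, all thick or all thin. A \textit{word} is a sequence $T_1\dots T_M$ of subsets of $U$, with a \textit{date} $a_i(c)\in[i]$ for each $c\in T_i$. Its patterns are the partial maps $P$ for which there is a clock $N\le M$, the \textit{pointer}, such that:
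\begin{itemize}
\item $P$ is undefined on $\{N=0\}$ and takes values in $T_i$ on $\{N=i\}$;
\item on $\{N=i\}$, the set $P^{-1}(c)$ agrees with a member of $\Gamma_c(\{N\ge a_i(c)\})$.
\end{itemize}
The word is held if this class is held. In the thin case all letters will be single colors, with $a_i=i$. Subwords of held words are then held. By Lemma~\ref{lem:follow}, a follower can move forward along a held word as directed by any process, displaying its current letter.

\begin{lemma}\label{lem:history}
Let $\mathcal T$ be a finite tree of words. There is a map $w:X\to\mathcal T$ whose values are held, such that each $O_v=\{x:w(x)\text{ extends }v\}$ is in $\Sg_\xi$ and the following holds. If $vT\in\mathcal T$ and the last letter has dates $a(c)$, then $\{w=v\}$ is covered by sets $G_c\in\Gamma_c(O_{v\restriction(a(c)-1)})$, $c\in T$, with $A\ne c$ on $G_c\cap\{w=v\}$.
\end{lemma}

\begin{proof}
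For each $z\in\mathcal T$ that is not held, fix an avoider $P_z$ with pointer $N_z$. Let $O_v^*$ be the intersection of the sets $\{N_z>|v|\}$ over all such $z$ extending $v$. Then $O^*_\emptyset=X$, and $O_v^*=\emptyset$ if $v$ is not held. Start with $O_\emptyset=X$. By the reduction property of $\Sg_\xi$, shrink the sets $O_v\cap O^*_{vT}$ to pairwise disjoint sets $O_{vT}$ with the same union. Let $w(x)$ be the longest $v$ with $x\in O_v$.

If $w(x)=v$, then $x\in O_v^*\setminus O^*_{vT}$. So $N_z(x)=|v|+1$ for some non-held $z$ extending $vT$. In the thin case this says that $A(x)\notin T$, and we take $G_c=O_v$. In the thick case let $G_c$ be the union of the sets $\{w=v,\ N_z=|v|+1,\ P_z=c\}$ over these $z$. It lies in the stated class because $O_{v\restriction(a-1)}\subseteq\{N_z\ge a\}$.
\end{proof}

We regard $w(x)$ as a word that grows during a process. In the thin case we specify $\mathcal T$ by a rule that assigns a set of \textit{cached} colors to each word. The children of $v$ are the words $vc$ with $c\in U$ not cached, and we cut each branch at its first non-held word. If $A(x)\in U$, the lemma shows that $A(x)$ is cached at $w(x)$.

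\subsection{Finite tools}

We may assume that $1/\eps$ is an integer. Put $\delta_0=\eps/20$.

\begin{lemma}\label{lem:match}
For every $C$ there is $q$ with the following property. For all $m\ge q$ there is a bipartite graph of maximum degree at most $q$ between $[m]\times[C]$ and at most $\eps m$ \textup{servers}, in which the neighbors of each server have distinct first coordinates. If elements of $[m]\times[C]$ arrive and depart, with at most $\delta_0m$ present at once, then each can be given a free adjacent server on arrival and keep it until departure.
\end{lemma}

\begin{proof}
By~\cite[Proposition~1]{FFP88}, such an online matching exists for up to $s$ simultaneous elements if every set of $z\le2s$ elements has at least $2z$ neighbors. Fix a large $D$, and let $n$ be the largest multiple of $D$ not exceeding $\eps m$. Take servers $[D]\times\mathbb Z_{n/D}$. Join $(c,i)$ to $(d,\pi_d(c)+i)$, where the $\pi_d$ are independent random permutations of $[m]$. For large $m$ the conditions on degrees and coordinates hold.

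Among $z$ elements, at least $z/C$ have the same second coordinate. By the AM--GM inequality, their neighbors all lie in a given set of $2z$ servers with probability at most $(3z/n)^{Dz/C}$, for $z\le n/4$. If $D$ is large in terms of $C$ and $\eps$, then
\[
\sum_{1\le z\le n/4}\binom{Cm}{z}\binom{n}{2z}(3z/n)^{Dz/C}<1.
\]
So we may take $s=\lfloor n/8\rfloor\ge\delta_0m$.
\end{proof}

Suppose a held word has $p$ successive segments. A \textit{slot} with offset $o\in\{0,\dots,p-1\}$ is a sequence of followers on this word. At time $\tau\in\mathbb N$ it uses segment $(\tau+o)\bmod p$ of follower number $\lfloor(\tau+o)/p\rfloor$. Suppose that at least half of all $n$-tuples of segments are good in some sense. By averaging, there are $n$ offsets that give a good tuple at half of the times in each period. Skipping the other times,
\begin{equation}\label{eq:supply}
n(2N/p+2)\text{ followers supply $N$ successive good tuples.}
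\end{equation}

A random set $F\subseteq Y$ is \textit{$t$-dispersed} if it meets each $t$-subset of $Y$ with probability at least $3/4$. In that setting a tuple of samples is good if every $t$-subset of $Y$ meets at least half of them. For fixed $t$ and a number of independent samples linear in $|Y|$, this has probability tending to $1$ as $|Y|\to\infty$, by Chernoff's bound.

\begin{lemma}\label{lem:random}
Suppose that for arbitrarily large $m$ we are given a random sequence of at least $\gamma m$ distinct elements of $[m]$. There are $p_+,p_-\ge0$ with $p_++p_-\ge\gamma/2$ such that the following statements, and their mirror images, hold. In each, the sets lie in one of the given alphabets.
\begin{enumerate}
\item[(a)] If $p_+>0$, then for every $g$ there are $Z_1<\dots<Z_g$ such that, with probability greater than $p_+/2$, there is a subword $z_1\dots z_g$ with $z_l\in Z_l$.
\item[(b)] If $p_+>0$, then for every $g$ there is $t$ such that for every $b$ the following exist: $b$-sets $Y_1<\dots<Y_g$, an event of probability greater than $p_+/2$, and on that event a subword $F_1\dots F_g$, where $F_l$ lists a subset of $Y_l$ that is conditionally $t$-dispersed.
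\item[(c)] If $p_+=0$, there are $\gamma'>0$ and arbitrarily large $Y$ such that, with probability greater than $\gamma'$, there is a decreasing subword with at least $\gamma'|Y|$ letters, all in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
At least $\gamma m/2$ letters occur with probability at least $\gamma/2$. Apply Ramsey's theorem and compactness to these letters. We obtain a random linear order on a random subset of $\mathbb Q$, whose law is invariant under increasing injections, and whose finite marginals are limits of marginals of the given sequences. Let $E_+$ be the event that there are arbitrarily long increasing subwords, and put $p_+=\Pr(E_+)$. Define $p_-$ likewise. The subset is infinite with probability at least $\gamma/2$, so $p_++p_-\ge\gamma/2$.

For bounded rational open intervals $I_1<\dots<I_g$ with disjoint closures, let $E(\vec I)$ be the event that there is a subword $z_1\dots z_g$ with $z_l\in I_l$. These events all have the same probability. So enlarging or shrinking an interval changes the event by a null set. Such moves connect any two tuples. Hence all $E(\vec I)$ agree almost surely, and each almost surely contains $E_+$. Large finite sets $Z_l\subseteq I_l$ give (a).

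For (b), take such sets $Z_1<\dots<Z_{2g+1}$. Whenever possible, select a subword $z_1\dots z_{2g+1}$ with $z_l\in Z_l$. Place $Y_l$ between $Z_{2l}$ and $Z_{2l+1}$, and let $F_l$ list the letters of $Y_l$ that occur between $z_{2l-1}$ and $z_{2l+1}$. For fixed $z<z'$, the indicators that $c$ occurs between $z$ and $z'$, for $z<c<z'$, form an invariant sequence. In such a sequence a $1$ followed by $t$ zeros has probability at most $1/(t+1)$, as one sees from the position of the last $1$ among $t+1$ terms. The letter $z_{2l}$ provides the $1$. So the probability that the selection succeeds and $F_l$ misses a given $t$-set is at most $|Z_{2l-1}||Z_{2l}||Z_{2l+1}|/(t+1)$. Take $t$ large.

If $p_+=0$, there is $M$ such that increasing subwords have length at most $M$ with probability at least $1-\gamma/8$. For any finite $Y$, at least $\gamma|Y|/4$ of its letters occur with probability at least $\gamma/4$. The Erd\H{o}s--Szekeres theorem gives (c).
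\end{proof}

\begin{lemma}\label{lem:courier}
For every $\beta>0$ there are $g$, $J$, and at most $\beta gJ$ \textup{couriers}, each with a sign, with the following property. When distinct elements of $[g]$ arrive one at a time, an online rule sends $J$ couriers to each of them, with fewer than $\beta g$ exceptions. A courier's visits are strictly increasing or strictly decreasing according to its sign.
\end{lemma}

\begin{proof}
Take $\beta$ rational and fix $h>9/\beta^2$. A \textit{plan} is an increasing or decreasing list of sets $Z_1,\dots,Z_h\subseteq[g]$. It succeeds on a sequence that has a subword $z_1\dots z_h$ with $z_l\in Z_l$. By Lemma~\ref{lem:random}(a), for large $g$, every random sequence of at least $\beta g$ distinct elements has a plan with success probability at least $\beta/8$. By the minimax theorem, some rational distribution on plans succeeds with probability at least $\beta/9$ on each such sequence. Choose $J$ so that $\beta gJ$ couriers realize this distribution.

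Each courier waits for its sets in turn. To each arrival send $J$ couriers waiting for it, or all of them if there are fewer. Every courier waiting for an exceptional arrival visits it. So a courier whose plan succeeds on the sequence of exceptions makes $h$ visits. With $\beta g$ exceptions there would be at least $h\beta^2gJ/9>gJ$ visits, which is impossible.
\end{proof}

\subsection{Indiscernible colors}

Put $\delta=\delta_0^2$ and $K=21/\delta$. Take $q$ from Lemma~\ref{lem:match} with $C=2K+1$, such that $\delta_0q$ is an integer. Put $Q=8q/\eps$.

Suppose that Proposition~\ref{prop} fails for $\eps$. Pass to an $\aleph_1$-saturated elementary extension of a sufficiently large fragment of the universe. By Ramsey's theorem and saturation, it contains a family $\mathcal B$ and distinct colors indexed by the standard rationals, order-indiscernible over $\mathcal B$, such that
\begin{equation}\label{eq:fail}
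\text{no nonempty finite set $U$ of these colors is covered by $4\eps|U|$ followers.}
\end{equation}
We work in this extension, where the preceding results hold by transfer. \textit{Sets of colors always have standard size, and constants are standard.} Bounds on clocks and lengths of words may be infinite integers. The notation $o(L)$ means an infinitesimal multiple of $L$. When applying Lemma~\ref{lem:random}, we take standard parts of probabilities.

Write $\beta\lesssim\alpha$ if sets of rank $\beta$ are Boolean combinations of a standard number of sets of rank at most $\alpha$. Write $\beta\ll\alpha$ if $\alpha\not\lesssim\beta$. Let $\Gamma$ and $L$ be attached to $\alpha$.
\begin{enumerate}
\item[(C5)] A set $P$ of rank $\ll\alpha$ lies in $\Gamma$ if $L$ is standard, and in $\CC_{o(L)}$ if $L$ is infinite.
\end{enumerate}
The first assertion follows from (C3). For the second, suppose $P\notin\CC_{\lfloor L/j\rfloor}$ with $j$ standard. Then every member of that class is $\preceq P$, and (C2) contradicts the assumption on the rank of $P$.

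For a $Q$-set $S$, let $\lambda(S)$ be the least rank at which $S$ is not held, the same rank being used for all colors. Reversing the order if necessary, we have $\lambda(S)\le\lambda(S')$ whenever $S<S'$. By indiscernibility, either always $\lambda(S')\lesssim\lambda(S)$ or always $\lambda(S)\ll\lambda(S')$. We contradict \eqref{eq:fail} in both cases.

\subsection{Comparable ranks}

Assume the first alternative. Fix $S_-<S_+$ and keep only the colors between them. Put $\alpha=\lambda(S_-)$. These colors are indiscernible over $\alpha$. Every $Q$-set is held at all ranks below $\alpha$ and has an avoider of rank at most $\lambda(S_+)\lesssim\alpha$.

If $\alpha=0$, the hull \eqref{eq:hull} is clopen. Continuous maps into $[k]$ are followers, by surjectivity. So $Q$ followers cover any $U$, contrary to \eqref{eq:fail}.

Otherwise attach $\Gamma,\xi,L$ to $\alpha$. The fibers of each of these avoiders have a common clock less than $C_0L$, for a constant $C_0$. Say that an interval of a word \textit{contains} a set of colors if they all occur in it. In the thick case we require them to occur in one letter, with dates inside the interval. A held word cannot have $C_0L$ disjoint intervals containing the same $Q$-set, since the avoider would then be one of its patterns. Averaging over $Q$-sets gives constants $C(\gamma)$ such that, for large $Y$,
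\begin{equation}\label{eq:count}
\begin{gathered}
\text{a held word has at most $C(\gamma)L$ disjoint intervals}\\
\text{that each contain $\gamma|Y|$ colors of $Y$.}
\end{gathered}
\end{equation}
Throughout this subsection $m=|U|$.

\subsubsection*{The thick case}

Fix a small $\delta_1>0$ and put $\rho=\delta_0/(2\delta_1)$. A \textit{round} consists of $\rho$ pairwise disjoint letters of size $\delta_1m$, all dated at the start of the round. Let $R(U)$ be the largest number of complete rounds in a held word made of rounds. It is $O(L)$ by \eqref{eq:count}.

Apply Lemma~\ref{lem:history} to the initial segments of words with $R(U)+1$ rounds. Let $N$ be the number of complete rounds of $w(x)$. Every $\delta_1m$-set disjoint from the current round is a possible next letter, so one of its colors is excluded by the lemma. We obtain a hull $H'_c\cup H_c$. Here $H'_c\in\Gamma$ says that $c$ occurs in the current round, and these sets have density at most $\delta_0/2$. The sets $H_c$ have density less than $\delta_1$ and common clock $N\le R(U)$.

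Suppose $R(U)<L$ for some large $U$. Match the colors of the hull to servers by Lemma~\ref{lem:match}. The fibers of each server's pattern have clock $N$, hence rank less than $\alpha$. So $\eps m$ followers cover $U$.

Otherwise, note that the standard part of $R(U)/L$ depends only on $m$. Choose a constant $\gamma\ge1/2$ such that $R(U)\le2\gamma L$ for all large $U$, and $R(U)\ge\gamma L$ for arbitrarily large $U$. In a word witnessing the latter, at least $\delta_0m/4$ colors occur in at least a $\delta_0/4$ fraction of the rounds. Fix $t\ge16\rho/\delta_0$. Call a $(t+1)$-set of these colors \textit{bad} if, in more than a $\delta_0/16$ fraction of the rounds, its least color occurs in a letter containing none of the others.

Among $2t+1$ colors, not all $(t+1)$-sets are bad. Indeed, in each round at most $\rho$ of the first $t+1$ colors are last among those colors in their letter, whereas badness would make each of them last with probability greater than $\delta_0/16$. By Ramsey's theorem there are a color $c_0$ and an arbitrarily large $V>c_0$ with no bad subset of $\{c_0\}\cup V$. Take as segments the rounds containing $c_0$; there are at least $\delta_0\gamma L/4$ of them. The letter containing $c_0$ is $t$-dispersed in $V$.

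Use the hull $H'_c\cup H_c$ for $V$, and take $n=2\delta_1|V|$ slots. By \eqref{eq:supply}, $n(32/\delta_0+2)$ followers supply a new good tuple for each value of $N$. This is at most $\eps|V|$ if $\delta_1$ is small. In a good tuple, fewer than $t$ colors belong to fewer than $t$ of the letters. By Hall's theorem, any $\delta_1|V|$ of the other colors can be matched to slots whose letters contain them. Match those with $x\in H_c$. This gives patterns of the word, because a pointer enters its round at the last increase of $N$.

The colors with $x\in H'_c$ and the fewer than $t$ exceptional colors are described by sets in $\Gamma$. Lemma~\ref{lem:match} serves them with $\eps|V|$ further followers. This contradicts \eqref{eq:fail}.

\subsubsection*{The thin case}

\textit{Step 1: deferring colors.} Put $\eta=\delta_0/(4q)$. Suppose a process defers and releases colors, with at most $\delta_0m/2$ deferred at once and at most $\eta Lm$ releases in total. We claim that $\eps m$ followers can display all deferred colors.

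Use Lemma~\ref{lem:match}, but never release a color from its server once it has been deferred $\lceil L/(2q)\rceil$ times. This retains at most $2q\eta m=\delta_0m/2$ additional colors. Each server starts idle and receives at most $L$ assignments; when $L\le2q$ it receives at most one. A total pattern of this form has fibers in $\CC_{L-1}$. So the class of such patterns is held, which proves the claim.

Cut each word into \textit{rounds}, ending a round as soon as it contains $\delta_0m/2$ distinct colors. By \eqref{eq:count}, a held word has at most $C_1L$ rounds, counting the unfinished one. We defer only colors that occur in the current round, keep them cached, and release them when the round ends. It now suffices to give a cache rule with at most $\eta Lm$ releases, under which $\eps m$ followers display the other cached colors.

\smallskip
\textit{Step 2: finding words.} Call the sign $+$ \textit{dense} if, for some $\gamma>0$ and arbitrarily large $U$, some held word consists of at least $\gamma L$ increasing segments, each of length at least $\gamma m$. Call it \textit{available} if there is $\gamma>0$ with the following property. For every $g$ there is $t$ such that, for all sets $Y_1<\dots<Y_g$ of equal size, some held word consists of at least $\gamma L$ segments of the form $F_1\dots F_g$, where $F_l$ is $t$-dispersed in $Y_l$ for a uniformly random segment. Define both notions for $-$ by reflection.

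By Lemma~\ref{lem:random}(a),(b) and indiscernibility, a dense sign is available. We may assume that for every large $U$ some held word has at least $\eta L$ complete rounds, since otherwise we can defer every letter. Apply Lemma~\ref{lem:random} to the first occurrences of the colors in a random round. If neither sign is dense, then (c) gives $p_+,p_->0$, and (b) makes both signs available. So either exactly one sign is dense, or both are available.

\smallskip
\textit{Step 3: exactly one sign is dense, say $+$.} After restricting to frequent colors, we may assume that each color of $U$ lies in at least a $\gamma/2$ fraction of the increasing segments. With probability at least $1/2$, a constant number of random segments together miss at most $\eta m/(2C_1)$ colors. By \eqref{eq:supply}, a \textit{squad} of $C_2$ followers supplies such a tuple in each round, where $C_2$ does not depend on $m$. Take $h=\lfloor\eps m/C_2\rfloor$ identical squads. Within a round, each squad can display any increasing sequence of colors that are not missed.

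Defer a missed color when it occurs. Give any other new letter to the first squad that is unused in this round or whose last letter is smaller. Cache the last letter of each squad. If no squad qualifies, defer all remaining letters of the round. In that event the round has a decreasing subword of length $h+1$, as in patience sorting. Since $-$ is not dense, for large $m$ this happens in fewer than $\eta L/2$ rounds. So there are at most $\eta Lm$ releases.

\smallskip
\textit{Step 4: both signs are available.} By \eqref{eq:supply}, a slot of either sign can be supplied in every round by $C_2$ followers, where $C_2$ does not depend on $g$. Put
\[
\delta_1=\frac{\eps}{9C_2},\qquad R=\frac{3C(\delta_1)}{\eta},\qquad\beta=\frac{\eta}{3RC_1}.
\]
Take $g$ and $J$ from Lemma~\ref{lem:courier}, then $t$ from availability. Let $U$ be the union of blocks $Y_1<\dots<Y_g$ of a large size $b$. Within a round, cut the letters from each block into \textit{phases} of $a=\delta_1b$ letters. Cache the letters of the current phases.

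A \textit{squad} now consists of $3a/J$ slots of one sign, whose segments form a good tuple for every block. Visiting blocks in the order given by its sign, a squad can handle $a/J$ distinct letters in each. It gives each letter to a slot that has not been used at this block and has the letter in its $F_l$. If there is no such slot, it defers the letter. Any $t$ letters meet the sets of more than $a/J$ slots, so fewer than $t$ letters are deferred per visit.

At the start of a round, station $J$ squads of each sign at each block. The $J$ positive squads handle its first phase. Run $R$ copies of Lemma~\ref{lem:courier}, with each courier carrying a squad of its own sign. When block $l$ finishes its $i$th phase, let $l$ arrive in the $i$th copy. Each courier sent to $l$ exchanges its squad for a different one of the squads of the same sign stationed there. The squad it takes away has not been used beyond $l$, so it remains usable at the courier's later stops. If $J$ couriers come, their squads handle the next phase. If fewer come, or if $i=R$, abandon the block and defer its remaining letters in this round.

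There are at most $2gJ+R\beta gJ\le3gJ$ squads, and hence at most $9\delta_1C_2m=\eps m$ followers. By \eqref{eq:count}, blocks abandoned with $i=R$ cause at most $C(\delta_1)Lm/R=\eta Lm/3$ releases. Other abandoned blocks cause at most $C_1LR\beta m=\eta Lm/3$. Letters deferred by squads cause at most $C_1LgRJt$, which is less than $\eta Lm/3$ for large $b$. This contradicts \eqref{eq:fail}.

\subsection{Separated ranks}

Now assume that $\lambda(S)\ll\lambda(S')$ whenever $S<S'$. Pass to a copy of $\mathbb Q$ in which each color $c$ has its own $Q$-sets $S_c^-<c<S_c^+$ of discarded colors, with $S_c^+<S_{c'}^-$ for $c<c'$. Put $\lambda_c^\pm=\lambda(S_c^\pm)$. Every $Q$-set of colors $\ge c$ is held at all ranks $\lesssim\lambda_c^-$. No $Q$-set of colors $\le c$ is held at $\lambda_c^+$.

\begin{lemma}\label{lem:box}
Every $8q$-set is held at $(\lambda_c^-)$, and no $q$-set is held at $(\lambda_c^+)$.
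\end{lemma}

\begin{proof}
Suppose the first assertion fails, and put $r=8q$. By indiscernibility, $\{c_1,\dots,c_r\}$ has an avoider at $(\lambda^-_{d_i})$ whenever $d_1\le c_1<d_2\le c_2<\cdots$. Divide a set $U$ of $Q^r$ colors into $Q$ equal intervals, and continue down to singletons. For an interval $W$ and $c\in W$, let $H_{c,W}$ be the complement of the union of the fibers over $c$ of those avoiders that use the pair $(d_i,c_i)=(\min W,c)$. Its rank is $\lesssim\lambda^-_{\min W}$.

For a non-singleton $W$, take $|W|/Q$ followers, each responsible for one color in every child of $W$. They can display all colors of the first child containing a $c$ with $x\in H_{c,W}$. Altogether we use $r|U|/Q=\eps|U|$ followers. Suppose they miss $A(x)\in U$, and let $W_1\supset\dots\supset W_{r+1}$ be the intervals containing $A(x)$. For each $i\le r$ there is $c_i\in W_i$ with $c_i<W_{i+1}$ and $x\in H_{c_i,W_i}$. The corresponding avoider then has no value at $x$, which is absurd. So $U$ is covered, contrary to \eqref{eq:fail}.

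Suppose the second assertion fails. Then $\{c_1,\dots,c_q\}$ is held at $(\lambda^+_{d_i})$ whenever $c_1\le d_1<c_2\le d_2<\cdots$. Let $U$ be the union of many sets $W_i$ of size $Q/\delta_0$, with further colors $d_i$ such that $W_i<d_i<W_{i+1}$. Use \eqref{eq:hull} on each $W_i$. This gives a hull of density at most $\delta_0$, whose sets for $W_i$ have rank $\ll\lambda_{d_i}^+$.

In Lemma~\ref{lem:match}, the graph joining colors that share a server has bounded degree. By the Hajnal--Szemer\'edi theorem on equitable colorings, we can arrange that each server meets each $W_i$ at most once. Match the colors of the hull in increasing order. A server's fiber over $c\in W_i$ has rank at most $\lambda_{d_i}^+$, so its pattern extends to a follower. Again $U$ is covered.
\end{proof}

We next choose thresholds between $\lambda^-_c$ and $\lambda^+_c$, using the stable lottery argument of~\cite{CJMW20}.

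\begin{lemma}\label{lem:lottery}
Let $|U|=4qj$. There are ranks $\alpha_c\le\lambda_c^+$ such that no $9q$-subset of $U$ is held at $(\alpha_c)$, and there are $j-8$ disjoint $q$-subsets with the following properties. On each we have $\alpha_c>\lambda_c^-$, and each is held at every $(\beta_c)$ with $\beta_c<\alpha_c$ for all $c$.
\end{lemma}

\begin{proof}
A finite product of well-orders has no infinite antichain. So each $S\subseteq U$ has finitely many minimal rank vectors at which it is not held. Let $\Omega$ consist of $0$ and all their coordinates. Let $\mathcal V$ be the finite set of vectors $v\in(\Omega\cup\{-1\})^U$ such that $\{c:v_c\ge0\}$ is held at $v$.

If $v,v^1,\dots,v^j$ are independent samples from any distribution on $\mathcal V$, then $v_c>\max_iv^i_c$ has probability at most $1/(j+1)$. By the minimax theorem, there is a random tuple $(v^1,\dots,v^j)$ whose coordinatewise maximum $M$ satisfies
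\[
\sum_{c\in U}\Pr(M_c<v_c)<4q\qquad\text{for all }v\in\mathcal V.
\]
Let $t_c\in\Omega\cup\{-1\}$ be largest with $\Pr(M_c\ge t_c)\ge1/2$. Each $v\in\mathcal V$ exceeds $t$ in fewer than $8q$ coordinates. Let $\alpha_c$ be the least element of $\{\lambda_c^+\}\cup\{\beta\in\Omega:\beta>t_c\}$.

No $8q$-set on which $\alpha_c<\lambda_c^+$ is held at $(\alpha_c)$. By Lemma~\ref{lem:box}, it follows that no $9q$-set is held there, and that fewer than $8q$ colors have $\alpha_c\le\lambda_c^-$. Those colors include all with $t_c=-1$.

Some outcome has $M_c\ge t_c$ for at least $2qj$ colors. Discard those with $\alpha_c\le\lambda_c^-$. Sort the rest by an index $i$ with $v^i_c\ge t_c$, and cut each class into $q$-sets, dropping remainders. This gives at least $j-8$ sets held at $(t_c)$. By the definition of $\Omega$, they are held at every vector strictly below $(\alpha_c)$.
\end{proof}

Call these $q$-sets \textit{rows}. Since $j$ is arbitrary, Ramsey's theorem and saturation give an infinite sequence of disjoint enumerated rows which, together with their ranks $\lambda_c^-$ and $\alpha_c$, is indiscernible over $\mathcal B$. Order their colors by $\alpha_c$. Then \eqref{eq:fail} still holds, and so do the following:
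\begin{enumerate}
\item[(R1)] $\alpha_c\ll\lambda^-_{c'}<\alpha_{c'}$ whenever $c<c'$;
\item[(R2)] every $q$-set is held at $(\lambda_c^-)$;
\item[(R3)] every row is held at all vectors strictly below $(\alpha_c)$;
\item[(R4)] no $9q$-set is held at $(\alpha_c)$.
\end{enumerate}
A \textit{column} consists of the colors in a fixed position of the rows. Attach $\Gamma_c,\xi_c,L_c$ to $\alpha_c$. For a set indexed by $c$, the notation $\CC_\ell$ refers to $\Gamma_c$. Call a set \textit{cheap for $c$} if it lies in $\CC_{KL_c}$ when $L_c$ is infinite, and in $\Gamma_c$ when $L_c$ is standard.

\begin{claim}\label{claim}
Every column has a nonempty finite subset $V$ for which there are at most $2\eps|V|$ followers and cheap sets $(H'_c)_{c\in V}$ of density at most $\delta$ with the following property. If $A(x)=c\in V$, then $x\in H'_c$ or one of the followers takes the value $c$ at $x$.
\end{claim}

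We first deduce a contradiction from the claim. By indiscernibility, it holds for every subset of the column whose size is a multiple of $|V|$. So for a suitable union $U$ of rows we have $2\eps|U|$ followers, and cheap sets $H'_c$ of density at most $\delta$ that remain to be served.

When $L_c$ is infinite, use (C2) to split $H'_c$ into $2K+1$ disjoint pieces in $\CC_{\lceil L_c/2\rceil+1}$. Otherwise use one piece. In each row, match the pieces containing $x$ to $\eps q$ servers by Lemma~\ref{lem:match}, in increasing order of color, stopping after $\delta_0q$ matches. A server's fiber over $c$ is one piece intersected with a set of rank $\ll\alpha_c$. By (C1) and (C5), it has rank less than $\alpha_c$. So (R3) turns these servers into $\eps|U|$ followers.

Let $R_c$ be the set of $x$ for which the matching in the row of $c$ stops before reaching $c$. These sets have density at most $\delta/\delta_0=\delta_0$. By (R1), $R_c$ has rank $\ll\lambda_c^-$. Match the colors with $x\in R_c$ in increasing order, applying Lemma~\ref{lem:match} to all of $U$. By (R2), this takes $\eps|U|$ followers. We have covered $U$ by $4\eps|U|$ followers, contrary to \eqref{eq:fail}.

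It remains to prove the claim. Fix a column. By indiscernibility, its algebras are all thick or all thin, its $L_c$ are all standard or all infinite, and its levels are all equal or pairwise distinct. For $c<c'$, (R1), (C3) and (C5) show that
\begin{equation}\label{eq:order}
\Gamma_c=\Gamma_{c'}\text{ and }L_c=o(L_{c'}),\quad\text{or}\quad\Gamma_{c'}\text{ contains every class $\CC_\ell$ of }\Gamma_c.
\end{equation}

\subsection{Proof of Claim~\ref{claim} for equal levels}

\subsubsection*{The thick case}

Fix a small $\delta_1\le\delta$. Let $M_c$ be the largest power of $2$ not exceeding $L_c$ if $L_c$ is infinite, and let $M_c=1$ otherwise. By (R4) and \eqref{eq:hull}, there is a least standard $j\ge0$ such that some nonempty finite set has a hull of density at most $\delta_1$ with $H_c\in\CC_{2^jM_c-1}$. Let $h$ be the size of that set. If $j=0$, the hull is cheap and we are done. Otherwise put $m_c=2^{j-1}M_c$.

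For a large $U$, let $M=\max_cm_c$ and $s=\delta_1|U|$. Divide $[M]$ into $m_c$ intervals of length $d_c=M/m_c$, called \textit{$c$-cells}. Consider words of length at most $M$ whose letters are $s$-subsets of $U$, with each color dated at the start of its current cell. Suppose no such word of length $M$ is held. Then the exclusions in Lemma~\ref{lem:history} give a hull of multiplicity less than $s$, with clocks $\lfloor|w|/d_c\rfloor<m_c$. This contradicts the choice of $j$. So fix a held word of length $M$.

The frequencies of the $s/\delta_1$ colors among its letters are at most $1$ and sum to $s$. By comparison with the harmonic series, there is $v\ge s/2$ such that the $v$th largest is at least $2s/(\kappa v)$, where $\kappa=O(\log(1/\delta_1))$. Hence there is a large $V\subseteq U$, of size divisible by $h$, whose colors have frequency at least $s/(\kappa|V|)$. Fix a hull $(H_c)_{c\in V}$ of density at most $\delta_1$ with clocks less than $2m_c$.

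Take $n=\lfloor\eps\delta|V|/18\rfloor$ slots, with the letters as segments. A slot \textit{offers} the colors of its current letter. Call a time good if every color of $V$ is offered by at least $sn/(2\kappa|V|)$ slots. By Chernoff's bound, we can choose the offsets so that at least half of the times in each period are good.

Run the clocks of the sets $H_c$, together with a time variable $\tau$ starting at $0$. Call $c$ \textit{young} if its clock has increased at a time at least $\tau-d_c$. After each stage, advance $\tau$ until it is good and at most $\delta|V|/2$ colors are young. Each color is young for at most $2m_c(d_c+1)\le4M$ times. So we leave at most $8M/\delta$ good times, and $\tau<(16/\delta+1)M$. The slots therefore use at most $18n/\delta\le\eps|V|$ followers.

At the final time, go through the colors that are not young in increasing order. Call $c$ \textit{blocked} if all slots offering it are already taken. If $c$ is not blocked and $x\in H_c$, give it the first free slot offering it. At most $\delta_1|V|$ slots are taken, and each offers at most $s$ colors. So at most $2\kappa\delta_1|V|^2/n$ colors are blocked. This is at most $\delta|V|/2$ if $\delta_1$ is small.

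Let $H'_c$ be the set where $c$ is young or blocked. The final time and the final set of young colors are described by Boolean combinations of events, which lie in every $\Gamma_c$. Apart from these, $H'_c$ depends only on the sets $H_{c'}$ with $c'<c$. So it is cheap, by (C5).

Finally we check that each follower is given a pattern of the word. At the final time $\tau$, its fiber over $c$ depends on the sets $H_{c'}$ for colors $c'\le c$ that are not young. By \eqref{eq:order}, either $H_{c'}\in\Gamma_c$, or $\Gamma_{c'}=\Gamma_c$ and $d_{c'}\ge d_c$. The pointer reached the date of $c$ later than time $\tau-d_c$. So in the second case the clock of $H_{c'}$ has not increased since that event, and (C1) applies.

\subsubsection*{The thin case}

Now all $\Gamma_c$ coincide, and $L_c=o(L_{c'})$ for $c<c'$. Let $m_c$ be the largest power of $2$ not exceeding $L_c$. Divide $[0,1)$ into $m_c$ equal \textit{$c$-cells}.

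For a large $U$, use the following cache rule. Keep a time, initially $0$, and stamp each new letter with it. Cache the colors that have occurred in their current cell. While $\delta|U|$ colors are cached, advance the time by the smallest cell length. End the word if the time reaches $1$. If no held word reaches $1$, Lemma~\ref{lem:history} shows that the cache is a hull of density at most $\delta$, with at most $2m_c$ changes for color $c$. This hull is cheap, and we are done.

So fix a held word that reaches $1$. On average a color occurs in at least a $\delta$ fraction of its cells. Hence there is a large $V$ whose colors each occur in at least $\delta m_c/2$ of their cells, and at most once in each. Put $\gamma=\eps\delta/20$. By (R4) there is a grouped hull on $V$ of density at most $\gamma$. By (C4), it is the limit of a process in which $c$ enters or leaves at most $Cm_c$ times, where $C$ does not depend on $|V|$. Ignoring the stages at which the density exceeds $\gamma$, we may assume that it never does.

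Let $\eta\le\gamma/(24C)$ be a power of $1/2$. Divide time into \textit{short $c$-cells} of length $d_c=\eta/m_c$, and call $\min_cd_c$ a step. Repeat the word with period $1$, using one follower for each period. Take $n=\eps|V|$ slots with independent uniform offsets $o\in[0,1)$. During a short $c$-cell $[\sigma,\sigma+d_c)$, a slot \textit{offers} $c$ if an occurrence of $c$ has its stamp in $o+[\sigma+2d_c,\sigma+3d_c)$.

Put $t=3/\eta$. At any fixed time, a slot offers at least one of any $t$ given colors with probability at least $\delta/4$. To see this, add the colors in increasing order. The offsets that work for a color before $c$ form a union of $o(m_c)$ intervals. If this union has measure less than $\delta/4$, it is disjoint from at least $\delta m_c/5$ of the intervals of length $d_c$ contributed by $c$. No point lies in three of those intervals. So adding $c$ increases the measure by at least $\delta\eta/10$, as required.

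Call a time good if, for every $t$ colors, at least $\delta n/8$ slots offer one of them. By Chernoff's bound, for large $V$ we can fix offsets for which the bad times in $[0,1)$ have measure at most $1/|V|$.

When a slot is assigned to $c$ during $[\sigma,\sigma+d_c)$, it moves to the offered occurrence. It is \textit{ahead} until time $\sigma+3d_c$. Unless reassigned, it stays assigned to $c$ as long as it is ahead or $c$ is in the current hull. Call $c$ \textit{blocked} if every slot offering $c$ is assigned to a smaller color. Start with $\tau=0$, and at each stage of the hull do the following.
\begin{enumerate}
\item Go through the colors of the current hull in increasing order. If $c$ has no slot and is not blocked, assign it an offering slot that is free or assigned to a larger color.
\item If $\tau$ is bad or more than $\gamma|V|$ slots are ahead, advance $\tau$ by one step and return to (1).
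\end{enumerate}
Pointers move forward, because $3d_{c'}<d_c$ for $c'>c$. By induction, $c$ receives at most $Cm_c+o(m_c)\le2Cm_c$ assignments. Each keeps a slot ahead for time at most $3d_c$. Therefore $\tau\le6C\eta/\gamma+1/|V|<1/2$, and two followers per slot suffice. At most $2\gamma|V|<\delta n/8$ slots are assigned at once, so fewer than $t$ colors are blocked at a good time.

Let $b_c$ count the completed short $c$-cells throughout which $c$ is blocked. Then $\sum_cb_cd_c\le t+1$. The assignments of smaller colors change only $o(m_c)$ times, so the blocked status of $c$ changes at most $2b_c+o(m_c)$ times. Thus it changes $3m_c$ times for at most $(t+1)/\eta$ colors. Let $H'_c$ be the set where $c$ is finally blocked or its status changes at least $3m_c$ times. These sets lie in $\CC_{4m_c}$, and their multiplicity is at most $t+(t+1)/\eta\le\delta|V|$ for large $V$. Every other color of the final hull is displayed. This proves the claim.

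\subsection{Proof of Claim~\ref{claim} for distinct levels}

Here the second alternative of \eqref{eq:order} always holds. In the two constructions below we process colors in increasing order of level. A choice made at $c$ may then depend on the outcomes of the events of earlier colors, since these define a finite $\Dg_{\xi_c}$ partition.

\subsubsection*{Infinite $L_c$}

Put $r=9q$ and $\theta=\delta/10$. By (R4), each $r$-set $S$ has an avoider whose fiber $G_c^S$ over $c$ has a clock $N_c^S\le L_c$. At color $c$ we will choose a probability distribution $\mu$ on the $r$-sets containing $c$. Form the clock
\[
N=\Bigl\lfloor\theta^{-1}\sum_S\mu(S)N^S_c\Bigr\rfloor\le L_c/\theta.
\]
Say that $S$ is \textit{killed at $c$} if $N_c^S$ increases after $N$ has reached its final value. The killed sets have $\mu$-measure less than $\theta$. Let $H'_c$ be the set of $x$ that lie in no $G_c^S$ with $S$ not killed at $c$. These sets form a hull.

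In the thick case $H'_c$ has clock $N$, by (C1). In the thin case its approximation changes at most once between increases of $N$, so $H'_c\in\CC_{2L_c/\theta+1}$. In both cases it is cheap. A set $S$ that is killed at none of its colors is not contained in $\{c:x\in H'_c\}$. So it suffices to choose $V$ and the distributions so that every set of more than $\delta|V|$ colors contains such an $S$.

Put $J=2r/\delta$ and $b_l=(r/\theta)^lb_0$, with $b_0$ large. Let $V$ consist of $J$ consecutive \textit{layers} of size $b_J$. Cut layer $l$ into consecutive \textit{windows} of size $b_l$. A subset of a window is \textit{heavy} if it contains at least a $\delta/2$ fraction of it. We maintain the following for all $i\le r$.
\begin{quote}
Let $T_1,\dots,T_i$ be heavy subsets of finished windows in strictly increasing layers, and let $S'$ consist of $r-i$ colors from later layers. Then $T_1,\dots,T_i$ have a transversal $S''$ such that $S''\cup S'$ is killed at no color of $S''$.
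\end{quote}
This is trivial for $i=0$. Consider a window $W$ in layer $l$. An \textit{expert} is a tuple $(T_1,\dots,T_{i-1},S')$, where the $T$'s are as above and lie in earlier layers, and $S'$ consists of $r-i$ colors from later layers. There are at most $r|V|^r2^{rb_{l-1}}\le2^{2\theta b_l}$ experts. At $c\in W$, an expert proposes the set $S''\cup\{c\}\cup S'$ given by the statement for $i-1$ and $\{c\}\cup S'$.

Give each expert weight $1$, and double its weight whenever its proposal is killed. Let $\mu$ be the weighted distribution of the proposals. The total weight grows by a factor of at most $1+\theta$ per color. So each expert has at most $2\theta b_l+b_l\log_2(1+\theta)<\delta b_l/2$ proposals killed. Every heavy $T_i\subseteq W$ therefore contains a color at which its proposal survives. This maintains the statement.

A set of more than $\delta|V|$ colors has heavy intersections with windows in at least $r$ layers. The statement for $i=r$ now finishes this case.

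\subsubsection*{Standard $L_c$}

Call a set \textit{simple for $c$} if it is $P\setminus O'$, with $P\in\Gamma_c(O)$ and $O,O'\in\Sg_{\xi_c}$. In the thick case we can take $O'=\emptyset$. In the thin case we can take $P=O$. We consider the following \textit{kinds} of sets: simple sets, sets in $\Gamma_c$, and, in the thin case, $\Sg_{\xi_c}$ sets and $\Pg_{\xi_c}$ sets. Say that a kind is held if every finite subset of the column is held for it. Otherwise, by indiscernibility, there is $r$ such that every $r$-set has an avoider with fibers of that kind.

Each kind is closed under intersection with sets in $\Gamma_c$, and $\Gamma_c$ contains the sets of all kinds for smaller colors. So applying Lemma~\ref{lem:match} in increasing order of color gives the following.
\begin{enumerate}
\item[($*$)] Suppose that sets $(H_c)_{c\in U}$ have density at most $\delta_0$, and that each is a disjoint union of $C$ sets of one held kind. If $U$ is large in terms of $C$, then $\eps|U|$ followers display all $c$ with $x\in H_c$.
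\end{enumerate}
A set in $\CC_\ell$ is a disjoint union of $\ell+1$ simple sets. So if the simple kind were held, ($*$) applied to a grouped hull would contradict \eqref{eq:fail}. Fix $r$ such that each $r$-set $S$ has an avoider with simple fibers $G_c^S$. Let $O^S_c\supseteq G_c^S$ be the set $O$ in the representation just described. If the kind $\Gamma_c$ is not held, then \eqref{eq:hull} gives a cheap hull and we are done. So assume that it is held.

\smallskip
\textit{Step 1: combining the avoiders.} Let $m=|U|$ be large and $\beta>0$ a small constant. Give each $T\subseteq U$ the weight $m^{-|T|}$. We maintain an antichain $\mathcal F$ of subsets of $U$, depending on $x$, with an $r$-set $S\supseteq T$ attached to each $T\in\mathcal F$. Initially $\mathcal F$ consists of all $r$-sets.

At color $c$, consider the members of $\mathcal F$ containing $c$. Let $O_c$ be the event that those for which $O_c^S$ has not yet occurred have total weight at most $\beta/m$.
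\begin{itemize}
\item If $O_c$ occurs, delete the members containing $c$ whose event $O_c^S$ had not occurred by that stage. Put $x$ in $E_c$ if $x\in G_c^S$ for one of the remaining members containing $c$.
\item If $O_c$ never occurs, remove $c$ from each member with $x\notin O_c^S$, keeping its attached set. Then retain only the minimal members.
\end{itemize}
The set $E_c$ is simple, it lies in $\Gamma_c(O_c)$ in the thick case, and $A\ne c$ on it.

Let $\Phi\le e$ be the total weight of the sets of size at most $r$ that contain a member of $\mathcal F$. A step of the first type removes weight at most $e\beta/m$ from this family. A step of the second type removes nothing and adds more than $\beta$, because $\mathcal F$ is an antichain. So each $x$ lies outside at most $e+e/\beta$ of the sets $O_c$. Also, in the end all but $e\beta m^r$ of the $r$-sets contain a member of $\mathcal F$.

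For each final member $T$, the value $c$ of its attached avoider at $x$ belongs to $T$, and either $x\notin O_c$ or $x\in E_c$. So $\{c:x\in O_c\setminus E_c\}$ contains no member of $\mathcal F$. For small $\beta$, it therefore has size at most $\delta_0m/2$.

\smallskip
\textit{Step 2.} We obtain sets $O_c\in\Sg_{\xi_c}$ and $H_c\in\Gamma_c(O_c)$ with these properties. The $H_c$ have density at most $\delta_0$. The number of $O_c$ missing any one point is bounded independently of $m$. If $A(x)=c$, then $x\in H_c$, or else $\Gamma_c$ is thick and $x\notin O_c$.

In the thick case take $H_c=O_c\setminus E_c$. In the thin case the hull $X\setminus E_c$ has density at most $\delta_0$, and each of its sets is the union of a $\Sg_{\xi_c}$ set and a $\Pg_{\xi_c}$ set. By ($*$) and \eqref{eq:fail}, these two kinds are not both held. If one is not held, then \eqref{eq:hull} gives a hull of bounded multiplicity of the other kind, so the other is not held either. Hence there are hulls $W_c\in\Sg_{\xi_c}$ and $F_c\in\Pg_{\xi_c}$ of bounded multiplicity. Redefine $O_c=W_c\cup(X\setminus F_c)$. By reduction, split $O_c$ into two $\Sg_{\xi_c}$ sets, one inside $W_c$ and one disjoint from $F_c$. Let $H_c$ be the first.

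\smallskip
\textit{Step 3.} Say that $c'$ is \textit{visible from} $c$ if $\Sg_{\xi_{c'}}\subseteq\Gamma_c$. Smaller colors are visible from $c$, and $c$ is visible from itself exactly in the thick case. By indiscernibility, larger colors are either always visible or never visible. For a finite set $S$ of colors, consider all patterns whose fibers have the form
\begin{equation}\label{eq:partial}
P_c\cap\bigcap\{\widetilde O_{c'}:c'\in S\text{ is visible from }c\},
\end{equation}
where $\widetilde O_c\in\Sg_{\xi_c}$ and the sets $P_c\in\Gamma_c(\widetilde O_c)$ are disjoint.

We show that a total pattern of this form has its fibers in the classes $\Gamma_c$. If larger colors are visible, then every $\widetilde O_c$ equals $X$, and Lemma~\ref{lem:level} applies. Otherwise $\Gamma_{c'}\subseteq\Dg_{\xi_c}$ for $c'<c$, and we use induction on $c$. The set $D$ where the value is at least $c$ is a $\Dg_{\xi_c}$ subset of $\widetilde O_c$. By Lemma~\ref{lem:level}, $P_c\cap D\in\Gamma_c$, and so the fiber over $c$ lies in $\Gamma_c$. Since the kind $\Gamma_c$ is held, this class of patterns is held too.

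Match the colors with $x\in H_c$ to servers in increasing order, by Lemma~\ref{lem:match}. Each server receives disjoint sets $P_c\in\Gamma_c(O_c)$. Its pattern \eqref{eq:partial}, with $\widetilde O_c=O_c$, extends to a follower. Let $H'_c$ be the union of the sets $X\setminus O_{c'}$ over the colors $c'$ that are visible from $c$ and share a server with it, allowing $c'=c$. Then $H'_c\in\Gamma_c$, and $H'_c$ contains every point of color $c$ that the followers miss. The matching graph has bounded degree, so these sets have bounded multiplicity. Their density is therefore at most $\delta$ for large $m$.

This proves Claim~\ref{claim}, and with it Proposition~\ref{prop} and Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:growth}}

\noindent Let $N^+(x)$ and $N^-(x)$ be the sets of out-neighbors and in-neighbors of $x$. The hypothesis forces $\theta<1$. Write $\theta=(1+\eta)n/(n+1)$, where $\eta>0$.

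\begin{proof}
Fix a finite Borel proper coloring, and start from a constant map into $[2n+1]$. As in~\cite{Che26}, each stage runs through the classes of the fixed coloring and recolors every vertex that currently agrees with an out-neighbor. Let $\varphi(y)$ count the recolorings of $y$ so far. For $x\in N^-(y)$, let $h(x,y)$ count those that gave $y$ the current color of $x$, and give $x$ the weight $(1+\eta)^{h(x,y)}$ at $y$.

When $y$ is recolored, at least $n+1$ colors are absent from $N^+(y)$. Among them, choose the least one that minimizes the total weight of the in-neighbors having that color. This rule is Borel by the Lusin--Novikov theorem. It multiplies the total weight at $y$ by at most $1+\eta/(n+1)$. Since $\log(1+\eta)\ge\eta/(1+\eta)$, we get
\[
h(x,y)\le\frac{1+\eta}{n+1}\,\varphi(y)+\frac{1+\eta}{\eta}\log|N^-(y)|.
\]
Between two recolorings of $x$, some out-neighbor must take the color of $x$. So, for a constant $C$ depending on $n$ and $\eta$,
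\[
\varphi(x)\le1+\sum_{y\in N^+(x)}h(x,y)\le C\log(2+d_1(x))+\theta\max_{y\in N^+(x)}\varphi(y),
\]
where an empty maximum is $0$. After any finite number of stages $\varphi$ is bounded. Iterating the inequality therefore gives
\[
\varphi(x)\le C\sum_{j\ge0}\theta^j\log(2+d_{j+1}(x)).
\]
The right side is finite and does not depend on the stage. So the colorings converge pointwise to a Borel map. A conflict in the limit would cause infinitely many recolorings of one vertex, so this map is a proper coloring.
\end{proof}

We close with what remains open. Our proof of Theorem~\ref{thm:main} uses compactness, and gives neither a rate of growth for $u(n)/n$ nor an explicit $n$ with $u(n)>2n+1$. In particular, it does not decide whether $u(3)=7$, or whether the exponent $3/2$ in~\cite{Wan26} is optimal. The graphs we construct have vertices of uncountable in-degree. We do not know whether the growth condition can be removed from Theorem~\ref{thm:growth}.

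\section*{AI Disclosure}

This paper, including its proofs, was produced by an AI system. It has not been refereed or formally verified.

\end{document}
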